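\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BC{\mathbb C}
\def\Qbar{\overline{\mathbb Q}}
\def\calB{\mathcal B}
\def\calO{\mathcal O}
\def\calR{\mathcal R}
\def\calM{\mathcal M}
\def\bA{\mathbf A}
\def\bB{\mathbf B}
\def\sz{\mathsf z}
\def\ve{\varepsilon}
\def\z{\zeta}
\def\vphi{\varphi}
\def\Li{\operatorname{Li}}
\def\diag{\operatorname{diag}}
\def\Vol{\operatorname{Vol}}
\def\Gal{\operatorname{Gal}}
\def\ord{\operatorname{ord}_p}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
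\title[The perturbative series determines the volume]{The perturbative series of a
cusped hyperbolic 3-manifold determines its volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the perturbative series of a cusped hyperbolic 3-manifold, with its
classical and 1-loop terms removed, determines the volume, the Bloch invariant and
the invariant trace field. It therefore determines the manifold up to finitely many
possibilities. The $k!$-loop invariants for any infinite set of $k$ already suffice.
We also show that the series determines the 1-loop invariant up to a cyclotomic
factor, that it is transcendental, and that the series of manifolds with distinct
volumes are linearly independent.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}
\label{sec.intro}

Dimofte and Garoufalidis~\cite{DG} attached a formal power series $\Phi_M(\hbar)$
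to an ideally triangulated cusped hyperbolic 3-manifold $M$, and Garoufalidis,
Storzer and Wheeler~\cite{GSW} proved that it is a topological invariant. In this
paper we ask what this invariant knows about $M$. Three lines of work lead to the
question.

The first is the volume conjecture~\cite{Kashaev}. In its refined
form~\cite{GZ:kashaev}, it predicts that the Kashaev invariant of a hyperbolic knot
is asymptotic to a product of a classical term given by the complex volume, a 1-loop
term, and the series $\Phi_M(\hbar)$. The first two factors have a geometric
meaning. The third has constant term $1$ and algebraic coefficients, and its
definition involves no value of the dilogarithm.

The second is resurgence, which predicts that the third factor remembers the first.
The singularities of the Borel transform of $\Phi_M$ should lie at differences of
complex volumes~\cite{GGM}. Borel summability is established in~\cite{FW} for the
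knots $4_1$ and $5_2$.

The third is arithmetic. Calegari, Garoufalidis and Zagier~\cite{CGZ} showed that
the cyclic quantum dilogarithm detects the Bloch group. Garoufalidis, Scholze,
Wheeler and Zagier~\cite{GSWZ} showed that series of the type of $\Phi_M$ are linked
$p$-adically to companion series at other roots of unity. We use these two ideas to
prove, for every $M$, that the series does remember the volume.

We first recall the definition. All manifolds are oriented, complete and of finite
volume. An ideal triangulation of $M$ with $N$ tetrahedra, together with one
peripheral curve on each cusp, gives Neumann--Zagier matrices $\bA,\bB$ and a vector
$\nu$. Let $\sz=(\sz_1,\dots,\sz_N)$ be the shapes of the complete structure. By
\cite[Sec.~2]{GSW}, the choices can be made so that $\sz_j\neq0,1$ and so that both
$\bB$ and the symmetric matrix
\[
\Lambda_M=-\bB^{-1}\bA+\diag\big(1/(1-\sz_j)\big)
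\]
are invertible. With $B_k$ the Bernoulli numbers ($B_1=-\frac12$), put
\be
\label{Psi}
\Psi(u,z;\hbar)=\exp\Big(-\sum_{\substack{k,\ell\geq0\\2k+\ell>2}}
\frac{B_k\,\hbar^{k-1}u^\ell}{k!\,\ell!}\Li_{2-k-\ell}(z)\Big).
\ee
Formal Gaussian integration in $u=(u_1,\dots,u_N)$ is defined by
\be
\label{bracket}
\langle f\rangle_\Lambda=\exp\Big(\frac\hbar2\sum_{i,j}(\Lambda^{-1})_{ij}
\frac{\partial^2}{\partial u_i\partial u_j}\Big)f\,\Big|_{u=0}.
\ee
Up to a factor $e^{c\hbar}$ with $c\in\BQ$, which will play no role, the series
of~\cite{GSW} is
\be
\label{PhiM}
\Phi_M(\hbar)=\Big\langle e^{\frac12u^t(\mathbf 1-\bB^{-1}\nu)}
\prod_{j=1}^N\Psi(u_j,\sz_j;\hbar)\Big\rangle_{\Lambda_M}
=\exp\Big(\sum_{n\geq2}S_n(M)\,\hbar^{n-1}\Big).
\ee
The number $S_n(M)$ is the \emph{$n$-loop invariant}. It lies in the invariant trace
field of $M$, and the first few have been computed for many knots~\cite{GSS}. Our
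results hold for every choice of the data above, including the peripheral curves.

Let $\xi(M)=\sum_j[\sz_j]\in\calB(\Qbar)$ be the Bloch invariant. It determines the
volume, and the Chern--Simons invariant modulo $\pi^2\BQ$~\cite{NY}. We say that a
statement holds \emph{for all sufficiently divisible $n$} if it holds for all
positive multiples of some positive integer. Here is our main result.

\begin{theorem}
\label{thm.main}
Let $M$ and $M'$ be cusped hyperbolic 3-manifolds with $\xi(M)\neq\xi(M')$, for
instance with different volumes. Then $S_n(M)\neq S_n(M')$ for all sufficiently
divisible $n$.
\end{theorem}

\begin{corollary}
\label{cor.main}
Let $M$ be a cusped hyperbolic 3-manifold.
\begin{itemize}
\item[(a)] The numbers $S_{k!}(M)$, for $k$ in any infinite set, determine the Bloch
invariant of $M$, its volume, and its Chern--Simons invariant modulo $\pi^2\BQ$.
\item[(b)] Only finitely many cusped hyperbolic 3-manifolds share these numbers, or
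the series $\Phi_M$, with $M$.
\item[(c)] For all sufficiently divisible $n$, the single number $S_n(M)$ generates
the invariant trace field of $M$. In particular, it is nonzero.
\end{itemize}
\end{corollary}

Some divisibility condition is needed, since the invariants of odd order do not see
the sign of the volume; see Section~\ref{sec.41}. The higher loops also remember
most of the 1-loop invariant $\tau_M$ of~\cite{DG}.

\begin{theorem}
\label{thm.1loop}
If $S_n(M)=S_n(M')$ for all large $n$, then $S_n(M)=S_n(M')$ for all $n\geq3$, the
difference $S_2(M)-S_2(M')$ is rational, and $\tau_M/\tau_{M'}$ lies in a cyclotomic
field.
\end{theorem}

The last result is an analogue of the Lindemann--Weierstrass theorem, with the Bloch
invariant in the role of the exponent.

\begin{theorem}
\label{thm.LW}
If $\xi(M_1),\dots,\xi(M_r)$ are pairwise distinct, then
$\Phi_{M_1},\dots,\Phi_{M_r}$ are linearly independent over $\BC(\hbar,e^\hbar)$. If
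$\xi(M_1),\dots,\xi(M_r)$ are linearly independent over $\BQ$, then the series are
algebraically independent over that field. In particular, $\Phi_M$ is always
transcendental over $\BC(\hbar,e^\hbar)$.
\end{theorem}

The proof treats the loop invariants as one treats Bernoulli numbers. For suitable
primes $p$, the numbers $(n-1)!\,S_n$ satisfy Kummer congruences and give rise to a
$p$-adic zeta function. Theorem~\ref{thm.main} follows once we know that the branch
through $n=0$ does not vanish identically. Its residue is expected to be the
$p$-adic volume, but the non-vanishing of $p$-adic regulators is an open problem. We
look instead at a character of conductor $p$. There we find a linear form in
$p$-adic logarithms of algebraic numbers, which is nonzero by~\cite{CGZ} and by
Brumer's theorem~\cite{Brumer}. This step is modelled on the classical proof that
$L_p(1,\chi)\neq0$.

The closest earlier work is~\cite{GSWZ}. Our integrality statement,
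Theorem~\ref{thm.padic}, is a version of its gluing theorem, which is proved there
for Nahm sums with an integral matrix. The method of deforming Nahm's equation and
lifting Frobenius is also taken from~\cite{GSWZ}, where it builds on the admissible
series of~\cite{KS}. A general manifold gives a rational matrix, so we include a
complete proof. For integral matrices, one could extract from~\cite{GSWZ,CGZ} that
the \emph{whole} series determines the Bloch class, although we have not seen this
stated. The non-vanishing of the individual loop invariants and the other results
above appear to be new.

We do not prove the asymptotic conjecture for the Kashaev invariant, nor that
$\Phi_M$ diverges. We recover the volume through the Bloch group and not by a limit
formula.

Finally, the three theorems are proved for arbitrary Nahm data, whether or not they
come from topology. These include the radial expansions of Nahm sums at
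$q=1$~\cite{GZ:asymptotics}. Thus, if the logarithm of that one expansion
terminates, then the associated Bloch class vanishes. In~\cite{CGZ} this conclusion
is reached under the stronger hypothesis of modularity.

\section{Preliminaries}
\label{sec.prelim}

\subsection{Formal Gaussian integration}

Let $\Bbbk$ be a field of characteristic zero, let $P\in\mathrm{GL}_N(\Bbbk)$ be
symmetric, and let $s=(s_1,\dots,s_N)$ be formal parameters. The
bracket~\eqref{bracket} is defined on $\Bbbk[[u]]((\hbar))[[s]]$, one power of $s$
at a time, and $\langle e^{v^tu}\rangle_P=e^{\frac\hbar2v^tP^{-1}v}$. We will need
the formal method of stationary phase.

\begin{lemma}
\label{lem.phase}
Let $f\in\Bbbk[[u,s,\hbar]]$, and let $U\in\Bbbk[[u,s]]$ vanish at $s=0$. Let $u_*$
be the critical point of $W=-\frac12u^tPu+U$ that vanishes at $s=0$, and write
$W(u_*+u)=W(u_*)-\frac12u^t\Lambda u+W_3(u)$ with $W_3=O(u^3)$. Then
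\[
\langle f\,e^{U/\hbar}\rangle_P=e^{W(u_*)/\hbar}\det(P^{-1}\Lambda)^{-1/2}
\big\langle f(u_*+u)\,e^{W_3(u)/\hbar}\big\rangle_\Lambda .
\]
The last bracket lies in $\Bbbk[[s,\hbar]]$ and is congruent to $f(u_*)$ modulo
$\hbar$.
\end{lemma}

\begin{proof}
For a vector $a$ and a symmetric matrix $T$ that vanish at $s=0$, we have
\[
\langle g\rangle_P=\big\langle g(u+a)\,e^{-(a^tPu+\frac12a^tPa)/\hbar}\big\rangle_P,
\qquad
\big\langle g\,e^{-u^tTu/2\hbar}\big\rangle_P=\det(1+P^{-1}T)^{-1/2}
\langle g\rangle_{P+T}.
\]
Order by order, these are polynomial identities between Gaussian moments. They hold
for real Gaussian integrals, and hence formally; compare~\cite[Sec.~3.1]{GSW}. Apply
the first with $a=u_*$ and then the second with $T=\Lambda-P$. For the last claim,
give $u$ weight $1$ and $\hbar$ weight $2$. The bracket preserves weights, and
$W_3/\hbar$ has only terms of positive weight.
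\end{proof}

\subsection{Nahm data}

The Bloch group $\calB(F)$ of a field $F$ is the kernel of $[z]\mapsto
z\wedge(1-z)$ modulo the five-term relation; we follow the conventions
of~\cite{CGZ}. It is finitely generated for a number field, and $\calB(\Qbar)$ is a
$\BQ$-vector space. Write $\{a\}$ for the class of $a$ in
$\Qbar{}^\times\otimes\BQ$, and use the same notation for vectors.

\begin{definition}
\label{def.datum}
A \emph{Nahm datum} $\Xi=(P,b,\ve,z)$ consists of a symmetric matrix
$P\in\mathrm{GL}_N(\BQ)$ and vectors $b\in\BQ^N$, $\ve\in\{\pm1\}^N$ and
$z\in(\Qbar\setminus\{0,1\})^N$. With $E=\diag(\ve_j)$, we require that
\be
\label{nahm}
E\{1-z\}=P\{z\}
\ee
and that $\Lambda=P+\diag\big(\ve_jz_j/(1-z_j)\big)$ is invertible. We define
\be
\label{PhiXi}
\Phi^\Xi(\hbar)=\Big\langle e^{b^tu}\prod_j\Psi(u_j,z_j;\ve_j\hbar)\Big\rangle_\Lambda
=\exp\Big(\sum_{n\geq2}S_n\hbar^{n-1}\Big),\qquad \xi=\sum_j\ve_j[z_j].
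\ee
\end{definition}

Since $P$ is symmetric and $\bigwedge^2\Qbar{}^\times$ is a $\BQ$-vector space,
Equation~\eqref{nahm} shows that $\xi\in\calB(\Qbar)$. There are three operations on
Nahm data:
\begin{itemize}
\item Direct sums multiply the series and add the classes $\xi$.
\item The datum $-\Xi=(-P,b,-\ve,z)$ has series $\Phi^\Xi(-\hbar)$ and class $-\xi$.
\item An automorphism $\sigma$ of $\Qbar$ gives a datum $\Xi^\sigma$ with invariants
$\sigma S_n$ and $\sigma\xi$.
\end{itemize}

\begin{lemma}
\label{lem.NZ}
For every $M$ there is a Nahm datum $\Xi$ with $\xi=\xi(M)$ and
$\Phi_M=e^{c\hbar}\Phi^\Xi$ for some $c\in\BQ$. Moreover, up to a rational factor
and a root of unity,
\be
\label{tauM}
\tau_M=\det(\Lambda)\prod_j(1-z_j)\,z_j^{-2b_j}.
\ee
\end{lemma}

\begin{proof}
Put $\Omega=\bB^{-1}\bA$ and $\mathsf b=\frac12(\mathbf 1-\bB^{-1}\nu)$. On diagonal
matrices $J$, the polynomial $\det(J-\Omega)$ is nonzero and affine in each entry.
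So it does not vanish at some $J$ with entries in $\{0,1\}$. Define
\[
E=2J-1,\qquad P=E(J-\Omega)E,\qquad z_j=\sz_j^{\ve_j},
\]
and let $b_j=\mathsf b_j$ if $\ve_j=1$ and $b_j=\frac12-\mathsf b_j$ otherwise. Then
$\Lambda=E\Lambda_ME$. With $\sz''=1-1/\sz$, the gluing equations give
$\{\sz''\}=-\Omega\{\sz\}$. Hence $\{1-z\}=\{\sz''\}+J\{\sz\}=(J-\Omega)E\{z\}$,
which is~\eqref{nahm}. We have $\xi=\xi(M)$ because $[1/z]=-[z]$.

The identities $\Li_0(z)+\Li_0(1/z)=-1$ and $\Li_{-k}(z)=-(-1)^k\Li_{-k}(1/z)$ for
$k>0$ imply that
\[
\Psi(-u,\sz;\hbar)=e^{\hbar/12+u/2}\,\Psi(u,1/\sz;-\hbar).
\]
So the substitution $u\mapsto Eu$ turns~\eqref{PhiM} into $e^{c\hbar}\Phi^\Xi$.

By definition~\cite{DG},
$\tau_M=\pm\frac12\det\big(\bA\diag(\sz'')+\bB\diag(\sz)^{-1}\big)\,
\sz^{f''}(\sz'')^{-f}$, where $\bA f+\bB f''=\nu$. The matrix here is
$-\bB\Lambda_M\diag(\sz'')$, and the monomial is $\sz^{\bB^{-1}\nu}$ up to a root of
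unity. This gives~\eqref{tauM} with $(\sz,\mathsf b)$ in place of $(z,b)$. Passing
to $(z,b)$ changes each factor by a root of unity.
\end{proof}

\subsection{The cyclic quantum dilogarithm}

For a primitive $m$-th root of unity $\z$, let
$D_\z(X)=\prod_{t=1}^{m-1}(1-\z^tX)^t$. Directly from the definition,
\be
\label{Dshift}
\frac{D_\z(\z X)}{D_\z(X)}=\frac{(1-X)^m}{1-X^m},\qquad
D_\z(X)D_{\z^{-1}}(X)=\prod_{t=1}^{m-1}(1-\z^tX)^m.
\ee
Let $F$ be a number field and $p$ an odd prime that is unramified in $F$. Let $\z$
have order $p$, put $K=F(\z)$, and let $\sigma_a\in\Gal(K/F)$ send $\z$ to $\z^a$.
Let $L$ be the field obtained from $K$ by adjoining the $p$-th roots of all elements
of $F$. By Kummer theory, $K^\times\cap L^{\times p}=F^\times K^{\times p}$.

\begin{theorem}[{\cite[Thm.~1.2, Lem.~2.4, Prop.~2.5]{CGZ}}]
\label{thm.CGZ}
There is an integer $M_F$, divisible by $6$ and by the discriminant of $F$, such
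that for $p\nmid M_F$ there is an injective homomorphism
\[
R_\z:\calB(F)/p\calB(F)\to K^\times/K^{\times p}
\]
with the following properties. We have $\sigma_a(R_\z(\xi))^a=R_\z(\xi)$ for all
$a$. If $\xi=\sum n_j[z_j]$ with $z_j\neq0,1$, then the image of $R_\z(\xi)$ in
$L^\times/L^{\times p}$ is $\prod_jD_\z(z_j^{1/p})^{n_j}$.
\end{theorem}

It follows that
\be
\label{project}
\theta\in R_\z(\xi)^2F^\times K^{\times p}\quad\Longrightarrow\quad
\prod_{a=1}^{p-1}\sigma_a(\theta)^a\in R_\z(\xi)^{-2}K^{\times p}.
\ee
In particular, $R_\z(\xi)^2\in F^\times K^{\times p}$ only if $\xi\in p\calB(F)$.

\section{A deformation of the series}
\label{sec.deform}

In this section we place $\Phi^\Xi$ in a family. Near one point of the parameter
space, the family is the expansion at $q=1$ of an explicit $q$-series.

\subsection{The parameters}

Put $Q=P^{-1}$, and fix a positive integer $d$ such that $dP$, $dQ$, $db$ and $dQb$
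are integral. Let $y=(y_1,\dots,y_N)$ be variables. In this section and the next, we
regard $z$, $\Lambda$ and
\be
\label{params}
s_j=z_j\prod_iy_i^{-dQ_{ji}\ve_i},\qquad \delta=\det(Q\Lambda),\qquad
\kappa=\delta\prod_jy_j^d,\qquad \tau=\kappa\,y^{-2dEQb}
\ee
as Laurent polynomials in $y$, by setting $z_j=1-y_j^d$. Formula~\eqref{PhiXi} then
defines a series $\Phi(y;\hbar)$, with coefficients
$S_n(y)\in\BQ[y^{\pm1},\delta^{-1}]$ for its logarithm. Differentiating, we find
\be
\label{jacobian}
\det(\partial s_j/\partial y_i)=(-d)^N\,\delta\cdot(\text{a monomial in }y).
\ee

Two points of the parameter space matter to us. The first is a point $y^0$ where $z$
takes the value prescribed by $\Xi$. There $\delta\neq0$, and by~\eqref{nahm} the
$s_j(y^0)$ are roots of unity. Up to a rational factor and a root of unity,
$\tau(y^0)$ is the right side of~\eqref{tauM}.

The second is $y=(1,\dots,1)$, where $s=0$ and $\delta=\tau=1$. Near it, $y=y(s)$ is
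a power series in $s$. The vector $u_*(s)=dQE\log y$ satisfies $z_j=s_je^{u_{*j}}$
and $Pu_*=E\log(1-z)$. So it is the critical point of
\[
W(u;s)=-\tfrac12u^tPu-\sum_j\ve_j\Li_2(s_je^{u_j}),
\]
and the Hessian there is $-\Lambda$. Let $V(s)=W(u_*(s);s)$. We write $s^m$ for
$(s_1^m,\dots,s_N^m)$.

\subsection{Expansions at roots of unity}

With $(q;q)_l=\prod_{i=1}^l(1-q^i)$, define
\be
\label{G}
G(s,q)=\sum_{l\in\BZ_{\geq0}^N}
\frac{q^{\frac12l^tQl+l^tQb}}{\prod_j(q^{\ve_j};q^{\ve_j})_{l_j}}\,s^l .
\ee
Fix a prime $p\nmid6d$. If $\z$ has $p$-power order and $r$ is a $p$-integral
rational number, then $\z^r$ is well defined. At $q=\z e^\hbar$ we interpret $q^r$
as $\z^re^{r\hbar}$.

The constant term at a root of unity $\z$ of order $p$ involves the following
expression. Let $s_j,\eta_j$ be elements of a $\BQ(\z)$-algebra, with $\eta_j$ and
$\kappa(\eta^p)$ invertible, and put $w_j=s_j\prod_i\eta_i^{dQ_{ji}\ve_i}$. Call
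$(s,\eta)$ \emph{admissible} if $w_j^p=1-\eta_j^{dp}$ for all $j$. In this case
\be
\label{cj}
c_j(0)=1,\qquad c_j(k+\ve_j)=c_j(k)\,(1-\z^kw_j)\,\eta_j^{-d}
\ee
defines functions $c_j$ on $\BZ/p$. We set
\be
\label{Theta}
\Sigma=\sum_{k\in(\BZ/p)^N}\z^{-\frac12k^tPk+k^tb}\prod_jc_j(k_j),\qquad
\Theta(s,\eta)=\kappa(\eta^p)^{1-p}\Big(\frac\Sigma g\Big)^{2p}
\prod_jD_{\z^{\ve_j}}(w_j)^2,
\ee
where $g=\sum_k\z^{-\frac12k^tPk}$. This Gauss sum is nonzero, since $P$ is
invertible modulo $p$. In Appendix~\ref{app.theta} we check that $\Theta$ does not
change when the $\eta_j$ are multiplied by powers of $\z$.

\begin{proposition}
\label{prop.expand}
(a) With $c_0=\frac12b^tQb$, we have
\[
G(s,e^\hbar)=e^{V(s)/\hbar-c_0\hbar}\,\tau(y(s))^{-1/2}\,\Phi(y(s);\hbar).
\]
(b) If $\z$ has order $m=p^r$, $r\geq0$, then there is a series $C_\z(s)$ with
$C_\z(0)=1$ such that
\[
G(s,\z e^\hbar)=e^{V(s^m)/m^2\hbar}\big(C_\z(s)+O(\hbar)\big).
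\]
(c) If $m=p$ and $\eta_j=y_j(s^p)^{1/p}$, then $(s,\eta)$ is admissible and
$C_\z(s)^{2p}\,\tau(y(s^p))=\Theta(s,\eta)$.
\end{proposition}

\begin{proof}
Let $q=\z e^\hbar$, and let $g$ be the Gauss sum modulo $m$. Completing the square
gives
\[
q^{\frac12v^tQv}=\frac1g\sum_{k\in(\BZ/m)^N}\z^{-\frac12k^tPk+k^tv}\,
\langle e^{v^tu}\rangle_P .
\]
Take $v=l+b$, and sum over $l$ by Euler's identity
\[
\sum_{l\geq0}\frac{X^l}{(q;q)_l}=\frac1{(X;q)_\infty}
=\exp\Big(\sum_{a\geq1}\frac{X^a}{a(1-q^a)}\Big).
\]
We obtain
\be
\label{Gint}
q^{c_0}G(s,q)=\frac1g\sum_k\z^{-\frac12k^tPk+k^tb}\Big\langle e^{b^tu}\prod_j
\frac1{(\z^{k_j}s_je^{u_j};q^{\ve_j})_\infty}\Big\rangle_P .
\ee

Suppose first that $m=1$. Expanding Euler's exponent gives
\[
\frac1{(ze^u;e^\hbar)_\infty}=(1-z)^{-1/2}
\exp\Big(-\frac{\Li_2(z)+\Li_1(z)u+\frac12\Li_0(z)u^2}\hbar\Big)\Psi(u,z;\hbar).
\]
Apply Lemma~\ref{lem.phase} to~\eqref{Gint}. The phase is $W(u;s)$, and
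$e^{b^tu_*}=y^{dEQb}$. This proves (a).

For general $m$, split Euler's exponent according to whether $m$ divides $a$. For
$m\nmid a$, use $(1-\z^a)^{-1}=-\frac1m\sum_{t=1}^{m-1}t\z^{at}$. The result is
\[
\log\frac1{(X;\z e^\hbar)_\infty}=-\frac{\Li_2(X^m)}{m^2\hbar}
-\frac12\log(1-X^m)+\frac1m\log D_\z(X)+O(\hbar).
\]
So every term of~\eqref{Gint} has the same phase $m^{-2}W(mu;s^m)$. Its critical
point is $u_*(s^m)/m$, its critical value is $V(s^m)/m^2$, and its Hessian is
$-\Lambda(y(s^m))$. Lemma~\ref{lem.phase} now gives (b), where $C_\z(0)=1$ because
$G(0,q)=1$.

For $m=p$, the critical point is $dQE\log\eta$. There $s_je^{u_j}=w_j$, and
$w_j^p=z_j(s^p)=1-\eta_j^{dp}$. By~\eqref{Dshift} and~\eqref{cj}, we have
$D_{\z^{\ve_j}}(\z^kw_j)^{1/p}=D_{\z^{\ve_j}}(w_j)^{1/p}c_j(k)$. Hence
\[
\z^{c_0}C_\z=\eta^{dEQb}\,\kappa(\eta^p)^{-1/2}\,\frac\Sigma g\,
\prod_jD_{\z^{\ve_j}}(w_j)^{1/p}.
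\]
Raising this to the power $2p$ gives (c).
\end{proof}

\section{\texorpdfstring{$p$-adic}{p-adic} integrality}
\label{sec.padic}

We keep the prime $p\nmid6d$ and write $q=1+x=e^\hbar$. We first prove an
integrality statement at $s=0$, and then carry it to the point $y^0$.

\subsection{Integrality at the origin}

Let $\calO=\BZ_p[[x]]$. It contains $q^r$ for all $r\in\BZ_p$, so the coefficients
of $G$ lie in its fraction field. Define
\[
H(s,q)=\log G(s,q)-\frac1p\log G(s^p,q^p)=\sum_{l\neq0}H_l(q)\,s^l .
\]

\begin{proposition}
\label{prop.origin}
We have $xH\in\calO[[s]]$.
\end{proposition}

\begin{proof}
For $r\in\BZ_p^N$, let $T^r$ be the substitution $s_i\mapsto q^{r_i}s_i$, and put
$Y_r=T^rG/G$. Comparing consecutive terms of~\eqref{G}, we find that
\be
\label{riccati}
Y_{\ve_je_j}=1-q^{(Qb)_j+\frac12Q_{jj}}\,s_j\,Y_{Qe_j},\qquad
Y_{r+r'}=Y_r\cdot T^rY_{r'} ,
\ee
where $e_j$ is the $j$-th basis vector.

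We claim that every $Y_r$ lies in $\calO[[s]]$. The constant terms are $1$. Suppose
that the claim holds in total degree at most $k$ in $s$. By the first equation
in~\eqref{riccati}, it holds in degree $k+1$ for $r=\ve_je_j$. By the second, it
then holds in degree $k+1$ for all $r\in\BZ^N$. After multiplication by a fixed
nonzero element $f\in\calO$, a given coefficient of $Y_r$ is a continuous function
from $\BZ_p^N$ to $\calO$, for the $(p,x)$-adic topology. The ideal $f\calO$ is
closed, so the claim extends to all $r\in\BZ_p^N$. This completes the induction.

It follows that $Y_{e_j}(s,q)^p/Y_{e_j}(s^p,q^p)\in1+p\,\calO[[s]]$. Its logarithm
is $p(T^{e_j}-1)H$. Therefore $(q^{l_j}-1)H_l\in\calO$ for all $j$. Since $l\neq0$,
we get $(q^{p^a}-1)H_l\in\calO$ for some $a$.

Let $\z$ have order $m=p^r>1$, and put $q=\z e^\hbar$. By
Proposition~\ref{prop.expand}(b), the polar parts of the two terms of $H$ are
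\[
\frac{V(s^m)}{m^2\hbar}\qquad\text{and}\qquad
\frac1p\cdot\frac{V(s^m)}{(m/p)^2\,p\hbar}.
\]
They are equal, so $H_l$ has no pole at $\z$. By Weierstrass division,
$(q^{p^a}-1)H_l$ is divisible in $\calO$ by $(q^{p^a}-1)/(q-1)$.
\end{proof}

\subsection{Analytic continuation in the parameters}

Let $\calR$ be the $p$-adic completion of $\BZ_p[y^{\pm1},\delta^{-1}]$.
By~\eqref{jacobian}, the latter ring is \'etale over $\BZ_p[s]$. So $\calR$ has a
unique lift of Frobenius $\vphi$ with $\vphi(s_j)=s_j^p$.

Expansion at $y=(1,\dots,1)$ gives a map $\calR\to\BZ_p[[s]]$. By \'etaleness, it
intertwines $\vphi$ with $s\mapsto s^p$. It is injective modulo $p$, because
$\calR/p$ is a localization of $\mathbb F_p[y]$. Hence we may view $\calR$ as a
$p$-adically closed subring of $\BZ_p[[s]]$, and
\be
\label{intersect}
\calR[1/p]\cap\BZ_p[[s]]=\calR .
\ee
By Proposition~\ref{prop.expand}(a),
\be
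\label{Hexp}
H=\frac\alpha\hbar+\frac1{2p}\log\frac{\vphi\tau}{\tau^p}
+\sum_{n\geq2}\big(S_n(y)-p^{n-2}\vphi S_n(y)\big)\hbar^{n-1},
\qquad \alpha=V(s)-\frac{V(s^p)}{p^2}.
\ee

\begin{proposition}
\label{prop.continue}
We have $\alpha\in\calR$ and $xH\in\calR[[x]]$. If $\z$ has order $p$ and
$\eta_j=(\vphi y_j)^{1/p}$, then
\be
\label{valueR}
\exp\big(2p\,H|_{q=\z}\big)=\Theta(s,\eta),
\ee
where the exponential converges in $\calR[\z]$.
\end{proposition}

\begin{proof}
Write $x/\log(1+x)=\sum_k\gamma_kx^k$. The $\gamma_k$ are $p$-adically unbounded,
since $\log(1+x)$ has a nonzero root in the open unit disc. All coefficients
in~\eqref{Hexp}, except possibly $\alpha$, lie in $\calR[1/p]$. So the coefficient
of $x^k$ in $xH$ is $\gamma_k\alpha+\rho_k$ with $\rho_k\in\calR[1/p]$. It lies in
$\BZ_p[[s]]$ by Proposition~\ref{prop.origin}.

Taking $k=0$ gives $\alpha\in\BZ_p[[s]]$. If $|\gamma_k|_p\geq1$, then
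$-\rho_k/\gamma_k\in\alpha+\gamma_k^{-1}\BZ_p[[s]]$, so this element lies in $\calR$
by~\eqref{intersect}. Thus $\alpha$ is a $p$-adic limit of elements of $\calR$, and
$\alpha\in\calR$. Using~\eqref{intersect} again, we get $xH\in\calR[[x]]$.

It follows that $2pH|_{q=\z}\in(\z-1)^{p-2}\calR[\z]$, so the exponential converges.
We may compute it in $\BQ_p(\z)[[s]]$. There Proposition~\ref{prop.expand}(a),(b)
gives $H|_{q=\z}=\log C_\z+\frac1{2p}\log\vphi\tau$, and part (c)
gives~\eqref{valueR}.
\end{proof}

\subsection{Specialization}

We return to the Nahm datum $\Xi$, and write $S_n$ and $\tau$ for the values at
$y^0$. Let $F$ be a finite Galois extension of $\BQ$ that contains the $y_j^0$ and
is large enough that $\xi\in\calB(F)$. Call $p$ \emph{good} if $p\nmid dM_F$ and if
the $y_j^0$ and $\delta(y^0)$ are units at all places above $p$. Almost all primes
are good. When several data are involved, we choose one field $F$ for all of them.

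Let $p$ be good, let $\z$ have order $p$, and put $K=F(\z)$. For a place $v\mid p$
of $F$, let $\calO_v$ be the completed ring of integers. Let
$\vphi_v\in\Gal(F/\BQ)$ be the Frobenius element, extended to $K$ so that it fixes
$\z$.

\begin{theorem}
\label{thm.padic}
There is an element $\Theta_p\in R_\z(\xi)^2F^\times K^{\times p}$ with the
following property. For every $v\mid p$ there is $\alpha_v\in\calO_v$ such that
\be
\label{hv}
h_v(q):=\frac{\alpha_v}\hbar+\frac1{2p}\log\frac{\vphi_v\tau}{\tau^p}
+\sum_{n\geq2}\big(S_n-p^{n-2}\vphi_vS_n\big)\hbar^{n-1}\;\in\;x^{-1}\calO_v[[x]]
\ee
and
\be
\label{valuev}
\exp\big(2p\,h_v(\z)\big)=\vphi_v\Theta_p .
\ee
\end{theorem}

\begin{proof}
Put $s^0=s(y^0)$. Its entries are roots of unity in $F$, so they have order prime to
$p$. Let $\pi:\calR\to\calO_v$ be evaluation at $y^0$. The maps $\pi\vphi$ and
$\vphi_v\pi$ agree modulo $p$ and on the $s_j$, so they are equal by \'etaleness.
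Applying $\pi$ to~\eqref{Hexp} and using Proposition~\ref{prop.continue}
gives~\eqref{hv}.

Let $s^1$ be the vector of roots of unity in $F$ with $(s^1)^p=s^0$. Choose $\eta$
with $\eta^p=y^0$. The pair $(s^1,\eta)$ is admissible, with $w_j^p=z_j$, and we put
$\Theta_p=\Theta(s^1,\eta)$. By Lemma~\ref{lem.theta}, this number does not depend
on the choice of $\eta$. Hence it lies in $K$. Moreover
$\vphi_v\Theta_p=\Theta(s^0,\eta')$ for any $\eta'$ with $(\eta')^p=\vphi_vy^0$.

The identity~\eqref{valueR} holds in the subring of $\BQ_p(\z)[[s]]$ generated over
$\calR[\z][1/p]$ by the series $(\vphi y_j)^{1/p}$. This is an integral extension,
so $\pi$ extends to it, with values in an algebraic closure of $F_v$. The extension
sends these series to some such $\eta'$. This proves~\eqref{valuev}.

In particular $\Theta_p\neq0$, so $\Sigma\neq0$. The numbers $\eta_j$, $w_j$ and
$\Sigma$ lie in $L$. By~\eqref{Theta} and~\eqref{Dshift},
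\[
\Theta_p\equiv\prod_jD_\z(w_j)^{2\ve_j}\equiv R_\z(\xi)^2\pmod{L^{\times p}}.
\]
We conclude because $K^\times\cap L^{\times p}=F^\times K^{\times p}$.
\end{proof}

\section{Recovering the Bloch invariant}
\label{sec.bloch}

In this section $p$ is a good prime that splits completely in $F$, and we fix a
place $v\mid p$. Thus $\calO_v=\BZ_p$ and $\vphi_v=1$. We drop $v$ from the
notation.

\subsection{Kummer congruences}

Every element of $\BZ_p[[x]]$ has the form $\int_{\BZ_p}q^t\,d\mu(t)$ for a unique
$\BZ_p$-valued measure $\mu$~\cite[Ch.~12]{Washington}. Write
$h=\alpha/x+\int q^t\,d\mu$. Comparing the coefficients of $\hbar^{n-1}$
in~\eqref{hv}, we obtain
\be
\label{moments}
(1-p^{n-2})\,(n-1)!\,S_n=\alpha\,\frac{B_n}n+\int_{\BZ_p}t^{n-1}\,d\mu(t)
\qquad(n\geq2).
\ee
The classical congruences for Bernoulli numbers~\cite[Ch.~5]{Washington} and for
$t^{n-1}$ now give the following.

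\begin{corollary}
\label{cor.kummer}
Let $r\geq1$ and $n,n'\geq r+2$, with $n\equiv n'\bmod(p-1)p^{r-1}$ and
$(p-1)\nmid n$. Then $(n-1)!\,S_n$ and $(n'-1)!\,S_{n'}$ lie in $\BZ_p$ and are
congruent modulo $p^r$.
\end{corollary}

\subsection{Non-vanishing}

The group $\mu_{p-1}\subset\BZ_p^\times$ acts on $x^{-1}\BZ_p[[x]]$ by $q\mapsto
q^\omega$. The projection
\[
h^\flat(q)=\frac1{p-1}\sum_{\omega\in\mu_{p-1}}\omega\,h(q^\omega)
\]
keeps exactly the terms $\hbar^{n-1}$ of~\eqref{hv} with $(p-1)\mid n$.

\begin{proposition}
\label{prop.brumer}
If $\xi\notin p\calB(F)$, then $h^\flat(\z)\neq0$.
\end{proposition}

\begin{proof}
The automorphism $\sigma_\omega$ of $K$ extends continuously to $\BQ_p(\z)$. So
\eqref{valuev} gives
\[
2p(p-1)\,h^\flat(\z)=\sum_\omega\omega\,\log_p\sigma_\omega(\Theta_p).
\]
Let $\Gamma\subset K^\times$ be the group generated by the
$\sigma_\omega(\Theta_p)$. Its elements are congruent to $1$ modulo $(\z-1)^2$ in
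$\BZ_p[\z]$. Hence $\log_p$ is injective on $\Gamma$, and $\Gamma$ is free of finite
rank.

Brumer's theorem~\cite{Brumer} states that $p$-adic logarithms of algebraic numbers
which are linearly independent over $\BQ$ are linearly independent over $\Qbar$.
Therefore the map $\Gamma\otimes\BZ[\mu_{p-1}]\to\BQ_p(\z)$ induced by $\log_p$ is
injective.

If $h^\flat(\z)=0$, it follows that
$\sum_\omega\sigma_\omega(\Theta_p)\otimes\omega=0$. Reduce this relation by the map
$\BZ[\mu_{p-1}]\subset\BZ_p\to\mathbb F_p$. We find that
$\prod_{a=1}^{p-1}\sigma_a(\Theta_p)^a\in K^{\times p}$. By~\eqref{project},
$R_\z(\xi)$ is trivial, which contradicts Theorem~\ref{thm.CGZ}.
\end{proof}

\begin{theorem}
\label{thm.nonzero}
If a Nahm datum has $\xi\neq0$ in $\calB(\Qbar)$, then $S_n\neq0$ for all
sufficiently divisible $n$.
\end{theorem}

\begin{proof}
The class $\xi$ has infinite order in the finitely generated group $\calB(F)$. So we
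can choose a good prime $p$, split completely in $F$, with $\xi\notin p\calB(F)$.
Let $n$ be a positive multiple of $p-1$. We show that the right side
of~\eqref{moments} is nonzero when $\ord n$ is large.

Suppose that $\alpha\neq0$. By the theorem of von Staudt and Clausen, $\ord B_n=-1$.
So the right side of~\eqref{moments} has negative valuation as soon as $\ord
n\geq\ord\alpha$.

Suppose that $\alpha=0$. Then $h^\flat=\int q^t\,d\mu^\flat$, where
\[
\int f(t)\,d\mu^\flat=\frac1{p-1}\sum_\omega\omega\int f(\omega t)\,d\mu .
\]
Let $\mu^\times$ be the restriction of $\mu^\flat$ to $\BZ_p^\times$. Since
$\mu^\flat(p\BZ_p)=0$, we have $h^\flat(\z)=\int\z^t\,d\mu^\times$. So
$\mu^\times\neq0$ by Proposition~\ref{prop.brumer}. Define
\[
Z(\lambda)=\int_{\BZ_p^\times}t^{-1}\langle t\rangle^\lambda\,d\mu^\times(t)
\qquad(\lambda\in\BZ_p),
\]
where $\langle t\rangle$ is the projection of $t$ to $1+p\BZ_p$. This function is
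given by a power series that converges on $\BZ_p$. For $k\geq1$, the moment
$\int t^{k-1}d\mu^\times$ equals $Z(k)$ if $(p-1)\mid k$, and vanishes otherwise. A
nonzero measure has a nonzero moment, so $Z$ is not identically zero.

Let $c\lambda^j$ be the lowest term of $Z$. When $\ord n$ is large, we have
\[
\ord Z(n)=\ord c+j\ord n<n-1,
\]
where the inequality holds because $n\geq p^{\ord n}$. On the other hand,
\[
\int t^{n-1}d\mu=\int t^{n-1}d\mu^\flat\equiv Z(n)\pmod{p^{n-1}}.
\]
So this integral is nonzero.
\end{proof}

\subsection{Application to manifolds}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let $\Xi$ and $\Xi'$ be the data of $M$ and $M'$ from Lemma~\ref{lem.NZ}. The datum
$\Xi\oplus(-\Xi')$ has Bloch class $\xi(M)-\xi(M')$. For even $n\geq4$, its $n$-loop
invariant is $S_n(M)-S_n(M')$. Now apply Theorem~\ref{thm.nonzero}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.main}]
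Part (a) follows because every positive integer divides $k!$ for large $k$. Part (b)
follows from (a) and the theorem of J{\o}rgensen and Thurston that only finitely many
hyperbolic 3-manifolds have a given volume~\cite{Thurston}.

For (c), let $\mathsf k$ be the invariant trace field. After conjugation, the
holonomy $\rho$ takes values in $\mathrm{PGL}_2(\mathsf k)$ and the shapes lie in
$\mathsf k$~\cite{NR}. Let $\sigma$ be an automorphism of $\Qbar$ that is not the
identity on $\mathsf k$. The Bloch--Wigner function maps $\sigma\xi(M)$ to the
volume of $\rho^\sigma$.

A representation of volume $\Vol(M)$ is discrete and faithful~\cite{Francaviglia},
and is then conjugate to $\rho$ in $\mathrm{PSL}_2(\BC)$ by Mostow rigidity. But
$\rho^\sigma$ is not conjugate to $\rho$, since $\mathsf k$ is generated by the
squares of traces. Hence $\sigma\xi(M)\neq\xi(M)$. Applying
Theorem~\ref{thm.nonzero} to $\Xi\oplus(-\Xi^\sigma)$, we get $\sigma S_n(M)\neq
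S_n(M)$ for all sufficiently divisible $n$. Since $\mathsf k$ has finitely many
embeddings, this proves (c).
\end{proof}

\section{Recovering the 1-loop invariant}
\label{sec.1loop}

In this section we use all good primes, and not only the split ones.

\begin{proof}[Proof of Theorem~\ref{thm.1loop}]
Let $\Xi$ and $\Xi'$ be Nahm data with $S_n=S_n'$ for all large $n$. Let $p$ be good
for both, and let $v\mid p$. By~\eqref{hv}, the difference $h_v-h_v'$ is a Laurent
polynomial $\sum_{k\geq-1}a_k\hbar^k$, and it lies in $x^{-1}\calO_v[[x]]$.

The function $\hbar=\log q$ vanishes at all roots of unity of $p$-power order.
Evaluating $\hbar(h_v-h_v')$ at $\z$ gives $a_{-1}=0$. The series $h_v-h_v'-a_0$
then has bounded coefficients and infinitely many zeros in the open unit disc, so it
vanishes.

Thus $S_n-S_n'=p^{n-2}\vphi_v(S_n-S_n')$ for all $n\geq2$. For $n\geq3$, comparing
valuations gives $S_n=S_n'$. The number $S_2-S_2'$ is fixed by almost all Frobenius
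elements, so it is rational.

Put $c=\tau/\tau'\in F$. Since $h_v-h_v'=a_0$, Equations~\eqref{hv}
and~\eqref{valuev} give $\vphi_v(c)/c^p=\vphi_v(\Theta_p/\Theta_p')$. Equivalently,
\[
(\vphi_v^{-1}c)^p=c\,\Theta_p'/\Theta_p .
\]
The right side does not depend on $v\mid p$, and $F$ contains no nontrivial $p$-th
root of unity. So $\vphi_v^{-1}c$ does not depend on $v\mid p$. By the Chebotarev
density theorem, any two conjugate elements of $\Gal(F/\BQ)$ have the same effect on
$c$. Therefore $c$ is fixed by the commutator subgroup, and it lies in a cyclotomic
field by the Kronecker--Weber theorem. Lemma~\ref{lem.NZ} completes the proof.
\end{proof}

\section{Linear independence}
\label{sec.LW}

Direct sums of Nahm data multiply the series and add the Bloch classes. Also
$\xi(M)\neq0$, since $\Vol(M)>0$. So Theorem~\ref{thm.LW} follows from
Lemma~\ref{lem.NZ} and the next statement, applied to the series themselves and to
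monomials in them.

\begin{theorem}
\label{thm.LWdata}
Let $\Xi_1,\dots,\Xi_r$ be Nahm data whose classes $\xi_i\in\calB(\Qbar)$ are
pairwise distinct. For every positive integer $e$, their series $\Phi_i$ are
linearly independent over $\BC[\hbar,q^{\pm1/e}]$.
\end{theorem}

\begin{proof}
Suppose that $\sum_ia_i\Phi_i=0$. We may assume that all $a_i$ are nonzero and, by
linear algebra, that they lie in $F[\hbar,q^{\pm1/e}]$. Regard $a_i$ as a polynomial
in $\hbar$, and let $a_i^0\in F[q^{\pm1/e}]$ be its lowest nonzero coefficient.
Choose a good prime $p\nmid e$, split completely in $F$, and so large that
\begin{itemize}
\item $\xi_i-\xi_j\notin p\calB(F)$ for $i\neq j$,
\item no $a_i^0$ vanishes at a root of unity of order $p$, and
\item the 2-loop invariants of the $\Xi_i$ are $p$-integral.
\end{itemize}
Let $h_i$, $\alpha_i$ and $\Theta_i$ be given by Theorem~\ref{thm.padic}. Let
$\calM\subset\BQ_p((x))$ be the field of meromorphic functions on the closed disc
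$|x|\leq|\z-1|$. It contains $\hbar$ and $\BZ_p[[x]]$.

Suppose first that $\alpha_i=\alpha_j$, and put $f=\Phi_i/\Phi_j$. By~\eqref{hv},
\be
\label{dwork}
\frac{f(q)^p}{f(q^p)}=\exp\big(p\,\tilde h(q)-p\,\tilde h(1)\big)\in1+px\,\BZ_p[[x]],
\qquad \tilde h=h_i-h_j .
\ee
We claim that $f\in1+x\BZ_p[[x]]$. Its coefficient $f_1$ is integral by the choice
of $p$. If $k\geq2$ and $f_1,\dots,f_{k-1}$ are integral, then the coefficient of
$x^k$ on the left side of~\eqref{dwork} is congruent to $(p-p^k)f_k$ modulo $p$. So
$f_k$ is integral, which proves the claim. Evaluating~\eqref{dwork} at $\z$ gives
\be
\label{radical}
f(\z)^{2p}=\frac{\Theta_i}{\Theta_j}\Big(\frac{\tau_i}{\tau_j}\Big)^{p-1}
\in R_\z(\xi_i-\xi_j)^2F^\times K^{\times p}.
\ee
For $i\neq j$, it follows from~\eqref{project} that $f(\z)\notin K$.

Next we compare series with different values of $\alpha_i$. Let $\partial=d/d\hbar$
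and $\lambda_i=\partial\log\Phi_i$. By~\eqref{hv},
\[
\lambda_i(q)-\lambda_i(q^p)=\rho_i(q),\qquad
\rho_i=\partial h_i+\alpha_i/\hbar^2 .
\]
The function $\rho_i$ is holomorphic on the open disc $|x|<|\z-1|$ and vanishes at
$q=1$. Hence $\lambda_i=\lambda_i(1)+\sum_{k\geq0}\rho_i(q^{p^k})$, and the sum of
the terms with $k\geq1$ is holomorphic on the closed disc. So $\lambda_i\in\calM$.
If $\alpha_i\neq\alpha_j$, then $\lambda_i-\lambda_j$ has a double pole at $\z$, and
therefore $\Phi_i/\Phi_j\notin\calM$.

It follows that series $\Phi_i$ with pairwise distinct $\alpha_i$ are linearly
independent over $\calM$. Indeed, take a shortest relation, divide it by one of its
terms, and differentiate. The result is a shorter relation over $\calM$, so it is
trivial. Thus the ratio of any two terms is constant, and some $\Phi_i/\Phi_j$ lies
in $\calM$, a contradiction.

The original relation therefore splits according to the value of $\alpha_i$, and we
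may assume that all $\alpha_i$ are equal. Divide it by $\Phi_1$ and by the largest
power of $\hbar$ that divides all $a_i$, and evaluate at $q=\z$. We obtain a
nontrivial $K$-linear relation among the numbers $(\Phi_i/\Phi_1)(\z)$.
By~\eqref{radical}, their $2p$-th powers lie in $K^\times$, and no ratio of two of
them lies in $K$. As $K$ contains the $2p$-th roots of unity, they are eigenvectors
of $\Gal(\Qbar/K)$ for distinct characters. Such numbers are linearly independent
over $K$, which is a contradiction.
\end{proof}

\section{The figure-eight knot}
\label{sec.41}

We illustrate the results with the knot $4_1$. The Neumann--Zagier datum
in~\cite[Sec.~7]{GSW} gives
\[
P=\begin{pmatrix}0&-1\\-1&0\end{pmatrix},\qquad b=0,\qquad\ve=(1,1),\qquad
z_1=z_2=e^{2\pi i/6}.
\]
We may take $d=1$ and $F=\BQ(\sqrt{-3})$, and then $p=7$ is good and split. Taking
the logarithm of the series computed in~\cite{GSW}, we find
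\[
S_3=-\frac1{54},\qquad S_4=-\frac{1081}{58320\sqrt{-3}},\qquad
S_5=\frac{49}{5832},\qquad S_6=\frac{110011}{7348320\sqrt{-3}}.
\]
The invariants $S_3$ and $S_5$ are rational, so they take the same values at the
complex conjugate solution, which has the opposite volume. The same holds for every
odd $n$: the knot is amphichiral, and reversing the orientation replaces $S_n$ by
$(-1)^{n-1}\overline{S_n}$ for $n\geq3$. The further coefficients listed
in~\cite{GSW} give
\[
2!\,S_3\equiv8!\,S_9\equiv1,\qquad
3!\sqrt{-3}\,S_4\equiv9!\sqrt{-3}\,S_{10}\equiv1\pmod7,
\]
in agreement with Corollary~\ref{cor.kummer}.

The invariant $S_6$ has valuation $-1$ at the places above $7$. By~\eqref{moments},
$\alpha$ is a unit. Hence $n!\,S_n$ has valuation $-1$ whenever $6\mid n$. In
particular, $S_n(4_1)\neq0$ for every positive multiple $n$ of $6$.

\appendix

\section{Complements on the constant term}
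\label{app.theta}

Here we supply the calculation used in the proof of Theorem~\ref{thm.padic}.

\begin{lemma}
\label{lem.theta}
Let $(s,\eta)$ be admissible, let $a\in(\BZ/p)^N$, and put
$\eta_j'=\z^{a_j}\eta_j$. Then $(s,\eta')$ is admissible and
$\Theta(s,\eta')=\Theta(s,\eta)$.
\end{lemma}

\begin{proof}
Put $k^0=dQEa$, so that $w_j'=\z^{k_j^0}w_j$ and $Pk^0=dEa$. Admissibility is clear.
The $c_j(k)$ are invertible, because $\prod_k(1-\z^kw_j)=\eta_j^{dp}$. From the
recursion~\eqref{cj},
\[
c_j'(k)=\z^{-d\ve_ja_jk}\,\frac{c_j(k+k_j^0)}{c_j(k_j^0)} .
\]
Taking the product over $j$ produces the factor $\z^{-k^tPk^0}$. This factor
completes the square in~\eqref{Theta}, and the shift $k\mapsto k-k^0$ gives
\[
\Sigma'=\z^{\frac12(k^0)^tPk^0-b^tk^0}\,\Sigma\,\prod_jc_j(k_j^0)^{-1}.
\]
On the other hand, \eqref{Dshift} and~\eqref{cj} give
$D_{\z^{\ve_j}}(w_j')=D_{\z^{\ve_j}}(w_j)\,c_j(k_j^0)^p$. Hence
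$\Sigma^p\prod_jD_{\z^{\ve_j}}(w_j)$ is unchanged, and so is $\Theta$.
\end{proof}

\end{document}
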